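\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\begin{document}

\title{Self-Avoiding Chains in Seven or More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Above four dimensions, a long self-avoiding polymer is expected to behave
like a random walk, whatever the size of its monomers and the strength of
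their repulsion. Existing proofs in Euclidean space need a small parameter.
We remove this requirement for rotation invariant chains in $\R^d$, $d\ge7$,
including the Gaussian chain with hard spheres of any diameter. We show that
the partition function is asymptotic to a pure exponential, that the
mean-square displacement is asymptotically linear, and that the rescaled
chain converges to Brownian motion. The proof uses no expansion. It combines
an exchange of tails between two independent chains with projection estimates
from geometric measure theory.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

\subsection{Introduction}

The standard model of a polymer in a good solvent is a chain of beads in
$\R^d$, joined by random bonds and penalized whenever two beads come close.
Its behaviour in high dimensions is the subject of a long-standing
prediction; see \cite{MS} for the lattice version.

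\begin{conjecture}\label{conj}
Let $d\ge5$. For every short-range repulsion, however strong, the partition
function of the $n$-step chain is asymptotic to a constant times $\mu^n$ for
some $\mu>0$, and the chain converges to Brownian motion on the scale
$\sqrt n$.
\end{conjecture}

Brydges and Spencer \cite{BS} introduced the lace expansion to prove Gaussian
behaviour on $\mathbb Z^d$, $d\ge5$, when the repulsion is weak. Slade
\cite{Sl} treated strict self-avoidance for large $d$. Hara and Slade
\cite{HS} reached $d\ge5$ for the nearest-neighbour walk, using computer
assistance to verify that the expansion parameter is small for this
particular model. Sufficiently spread-out walks are covered in \cite{MS}.

The closest earlier result in continuous space is due to Avena, Bolthausen
and Ritzmann \cite{ABR}, who proved a local central limit theorem for
Gaussian chains with weak repulsion in $d\ge5$. Recently, Duminil-Copin,
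Markar, Panis and Slade \cite{DMPS} replaced the lace expansion by a
comparison with random walk; to our knowledge their applications also need a
small parameter. Hutchcroft \cite{Hu} obtained mean-field behaviour for
arbitrary repulsion on graphs with a non-unimodular transitive group of
automorphisms, a structure that Euclidean space lacks. We know of no earlier
proof, in any fixed dimension, of Conjecture~\ref{conj} for arbitrary
repulsion.

We prove the conjecture for $d\ge7$ and the class of isotropic chains defined
in Subsection~\ref{sec:back}. This class contains the Gaussian chain with
hard spheres of any diameter, and with any radial repulsive potential of
finite range.

\begin{theorem}\label{thm:main}
Let $d\ge7$, and assume {\rm(A1)} and {\rm(A2)} below. There are constants
$\mu,\beta,D,C\in(0,\infty)$ such that:
\begin{enumerate}
\item[(a)] $Z_n\sim\beta\mu^n$ as $n\to\infty$;
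\item[(b)] $\P_n(|x_n-y|\le R)\le C(R/\sqrt n)^d$ for all $y\in\R^d$ and
$R,n\ge1$;
\item[(c)] $\E_n|x_n|^2\sim Dn$ as $n\to\infty$;
\item[(d)] under $\P_n$, the linearly interpolated path
$(x_{nt}/\sqrt n)_{0\le t\le1}$ converges in law, in the uniform topology, to
Brownian motion with covariance matrix $(D/d)I$.
\end{enumerate}
\end{theorem}

Sections \ref{sec:cut} and \ref{sec:thick} contain the main argument, which
shows that two independent chains avoid each other with probability bounded
below. Section~\ref{sec:count} deduces parts (a) and (b), and
Section~\ref{sec:limit} proves (c) and (d). Dimensions five and six remain
open. Our proof also does not cover lattice walks or bonds of fixed length.

Several ingredients have precedents. Sliding two objects apart until they
just touch is how Madras \cite{Ma} joins polygons. Exchanges of pieces
between independent samples play a role in the recent proof of $p_c<p_u$ for
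non-amenable percolation \cite{OAI}. Lemmas \ref{lem:frostman} and
\ref{lem:near} are discrete forms of Frostman's lemma and of the energy proof
of Marstrand's projection theorem; see \cite[Chapters 8--9]{Mat}. The marked
bonds of Subsection~\ref{sec:marks} are in the spirit of Kesten's pattern
theorem \cite{Ke}.

\subsection{Background: chains, blocks, and generating functions}
\label{sec:back}

Throughout, $d\ge7$, and $B_r$ is the closed ball of radius $r$ about the
origin. The model has two ingredients.
\begin{itemize}
\item[(A1)] The bond law has a radial probability density $f$ on $\R^d$, with
$\int|x|^8f(x)\,dx<\infty$ and $\inf_{B_r}f>0$ for every $r$.
\item[(A2)] The potential $V:\R^d\to[0,\infty]$ is a radial Borel function
with bounded support.
\end{itemize}
After rescaling space, we may assume that $V$ vanishes outside $B_1$.

A \emph{chain} of length $n$ is a sequence of \emph{beads}
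$\gamma=(x_0,\dots,x_n)$ in $\R^d$ with $x_0=0$. Its \emph{bonds} are
$b_i=x_i-x_{i-1}$. Its energy and the partition function are
\[
H(\gamma)=\sum_{0\le p<q\le n}V(x_q-x_p),\qquad
Z_n=\int e^{-H(\gamma)}\prod_{i=1}^n f(b_i)\,db_i ,
\]
with $Z_0=1$. Dividing the measure in the integral by $Z_n$ gives the
probability measure $\P_n$. It is invariant under the orthogonal group, and
under traversing the chain backwards. We also write $\gamma$ for the set of
beads, and $\gamma\circ b\circ\gamma'$ for the chain whose bonds are those of
$\gamma$, then $b$, then those of $\gamma'$.

A \emph{block} is a run of consecutive bonds, regarded as a chain in its own
right. If the bonds of $\gamma$ are divided into blocks
$\gamma^1,\dots,\gamma^k$, then $V\ge0$ gives
\begin{equation}\label{eq:rep}
H(\gamma)\ge H(\gamma^1)+\dots+H(\gamma^k).
\end{equation}
Thus $Z_n$ is submultiplicative, and $\mu:=\lim Z_n^{1/n}=\inf Z_n^{1/n}$
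exists. It is positive, since $H=0$ when every bond has first coordinate
larger than $1$. Put
\[
z_c=1/\mu,\qquad a_n=Z_nz_c^n\ge1,\qquad \chi(z)=\sum_{n\ge0}Z_nz^n .
\]
For $z\in[z_c/2,z_c)$, let $\M_z=\sum_n z^nZ_n\P_n$ and $\P_z=\M_z/\chi(z)$.
These are measures on chains of all finite lengths. Constants $c,C>0$ may
change from line to line, but never depend on $z$ or $n$.

Besides Kolmogorov's tightness criterion, we use three classical facts.
\begin{itemize}
\item If $\alpha_1,\dots,\alpha_k\ge1$ and the $\eps_i$ are independent
uniform signs, then $\sum\eps_i\alpha_i$ lies in a given open interval of
length $2$ with probability at most $k^{-1/2}$. This is the Littlewood--Offord
inequality of Erd\H os \cite{Er}.
\item The uniform law on the sphere of radius $t$ in $\R^d$ has Fourier
transform bounded by $C(1+t|\xi|)^{-(d-1)/2}$.
\item If $u_n\ge0$ and $(1-s)\sum u_ns^n\to\beta$ as $s\uparrow1$, then
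$n^{-1}\sum_{l<n}u_l\to\beta$. This is the Hardy--Littlewood Tauberian
theorem.
\end{itemize}

\subsection{The general strategy}

Project the chain along the vertical direction, and look for bonds that
separate the projected past from the projected future. The vertical signs of
such bonds are independent coin tosses. Hence the number of them near the
origin obeys a bound of random walk type, whatever the potential.

Now suppose that two independent chains are thick enough at scale $r$ to be
likely to meet. Then their projections can be placed side by side, just
touching, in about $r^{d-2}$ ways. Exchanging tails at the point of contact
produces two chains, each with a separating bond, and by \eqref{eq:rep} this
costs only a constant factor. For $d\ge7$ there are too few separating bonds
to account for so many contacts, so thickness is unlikely. We apply this at
the \emph{largest} thick scale, where the more distant parts of the chains
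are known to be thin and do not get in the way. This choice takes the place
of a small parameter.

\section{Cut bonds}\label{sec:cut}

\subsection{Definition}

Write $x=(\pi x,h(x))$, where $\pi x\in\R^{d-1}$ is the \emph{horizontal}
part and $h(x)\in\R$ is the \emph{height}.

\begin{definition}
The bond $b_i$ is a \emph{cut bond} if $|h(b_i)|\ge1$ and
$|\pi x_q-\pi x_p|>1$ for all $p<i\le q$. We write $N$ for the number of cut
bonds.
\end{definition}

Changing the sign of $h(b_i)$ at a cut bond does not change $f(b_i)$, the
energy, or the set of cut bonds. This has the following consequence.

\begin{note}\label{note:signs}
Under $\P_n$, condition on all $\pi b_i$, all $|h(b_i)|$, and the signs of
$h(b_i)$ for the bonds that are not cut bonds. The remaining signs are then
independent and uniform.
\end{note}

Beads on opposite sides of a cut bond do not interact. So, if $\gamma_i^-$
and $\gamma_i^+$ are the blocks before and after $b_i$, then for $F\ge0$,
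\begin{multline}\label{eq:glue}
\int\sum_{i:\,b_i\text{ cut}}F(\gamma_i^-,b_i,\gamma_i^+)\,\M_z(d\gamma)\\
=z\iiint F(\gamma,b,\gamma')\,
\one\{b\text{ is a cut bond of }\gamma\circ b\circ\gamma'\}\,
\M_z(d\gamma)\,f(b)\,db\,\M_z(d\gamma').
\end{multline}

\subsection{Bounding cut bonds near the origin}

Fix a real $\rho\ge1$ and an integer $\ell\ge1$. A chain is
\emph{$(\rho,\ell)$-narrow} if the heights of its beads in the cylinder
$\{|\pi x|\le\rho\}$ occupy at most $\ell$ of the intervals $[j,j+1)$,
$j\in\mathbb Z$. Let $K$ be the number of cut bonds $b_i$ such that
$x_{i-1}\in B_\rho$ and $(x_0,\dots,x_{i-1})$ is $(\rho,\ell)$-narrow.

\begin{lemma}\label{lem:K}
For every $n$, we have $\E_nK\le C\rho\ell$.
\end{lemma}

\begin{proof}
Let $i_1<i_2<\cdots$ index the cut bonds with $|\pi x_{i-1}|\le\rho$.
Condition on everything except the signs $\eps_1,\eps_2,\dots$ of their
heights. By Note~\ref{note:signs},
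\[
Y_j:=h(x_{i_j-1})=c_j+\sum_{l<j}\eps_l\alpha_l ,
\]
with fixed $c_j$, fixed $\alpha_l\ge1$, and independent uniform signs.

Put $q=100\ell^2$. Consider $q$ consecutive terms of $(Y_j)$, and condition
on the signs that determine the earlier terms. By the Littlewood--Offord
inequality, the expected number of ordered pairs of these $q$ terms at
distance less than $1$ is at most $q+2q\sum_{u<q}u^{-1/2}\le5q^{3/2}$. If the
terms occupy at most $\ell$ unit intervals, there are at least
$q^2/\ell=10q^{3/2}$ such pairs. This therefore has conditional probability
at most $1/2$.

If $b_{i_j}$ is counted by $K$, then $Y_1,\dots,Y_{\lfloor j/2\rfloor}$ occupy
at most $\ell$ intervals, and $|Y_j|\le\rho$. The first event has probability
at most $2^{-\lfloor j/(2q)\rfloor}$. Given the signs that determine it, the
second has probability at most $C\rho/\sqrt j$. Summing over $j$ gives
$C\rho\sqrt q$.
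\end{proof}

\subsection{Exchanging tails}

\begin{definition}
Let $\gamma=(x_i)$ and $\gamma'=(x'_j)$ be chains. The pair $(i,j)$ is a
\emph{contact} if there is $u\in\R^{d-1}$ with $|u|=2$ and
\[
\dist\bigl(\pi(\gamma-x_i),\ \pi(\gamma'-x'_j)+u\bigr)\ge2 .
\]
Let $T(\gamma,\gamma')$ be the number of contacts with $x_i,x'_j\in B_\rho$
if both chains are $(\rho,\ell)$-narrow, and let it be $0$ otherwise.
\end{definition}

\begin{lemma}\label{lem:exchange}
If $\gamma,\gamma'$ are independent with law $\P_z$, then
$\E\,T(\gamma,\gamma')\le C(\rho\ell)^2$.
\end{lemma}

\begin{proof}
For chains $L,U$, put
\[
\lambda(L,U)=\one\{L\text{ is narrow and ends in }B_\rho\}
\int\one\{b\text{ is a cut bond of }L\circ b\circ U\}f(b)\,db .
\]
By \eqref{eq:glue} and Lemma~\ref{lem:K},
\[
\iint\lambda\,d\M_z\,d\M_z=z^{-1}\chi(z)\,\E_zK\le C\chi(z)\rho\ell .
\]

Take a contact $(i,j)$ counted by $T$, with its vector $u$. Split $\gamma$ at
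$x_i$ into an initial block $L$ and a final block $U$. Split $\gamma'$ at
$x'_j$ into $L'$ and $U'$. Every $b$ with $|\pi b-u|<1$ and $1\le h(b)\le2$ is
a cut bond of $L\circ b\circ U'$. The same holds for $L'\circ b\circ U$, with
$-u$ in place of $u$. Since $f$ is bounded below on $B_4$, we get
$\lambda(L,U')\lambda(L',U)\ge c$.

By \eqref{eq:rep}, summing over $i$ and integrating $\gamma$ against $\M_z$ is
dominated by integrating $(L,U)$ against $\M_z\otimes\M_z$. The same is true
for $\gamma'$. Hence
\[
\chi(z)^2\,\E\,T\le C\int\lambda(L,U')\lambda(L',U)\,d\M_z^{\otimes4}
\le C\chi(z)^2(\rho\ell)^2 .\qedhere
\]
\end{proof}

\section{Thick scales}\label{sec:thick}

\subsection{Definition}

Set
\[
m=d-2,\qquad s=\frac m2,\qquad \delta=\frac1{100},\qquad
\kappa=\frac{2(d-1)}{d+2}\in(1,2).
\]
For finite sets $X,X'\subset\R^d$, let $\CC(X)$ be the infimum of
$\sum_k r_k^s$ over covers of $X$ by balls of radii $r_k\ge1$. Let
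$\CC(X,X')$ be the infimum of $\sum_kr_k^m$ over covers of $X\times X'$ by
sets each of which is a product of two balls of the same radius $r_k\ge1$.
Both quantities are unchanged when $X$ and $X'$ are rotated separately.

\begin{lemma}\label{lem:frostman}
There is a measure $\theta$ on $X\times X'$, of total mass
$|\theta|\ge c\,\CC(X,X')$, that gives mass at most $t^m$ to any product of
two balls of radius $t\ge1$. Moreover,
$\CC(X,X')\ge c_1\CC(X)\CC(X')$ for a constant $c_1=c_1(d)>0$.
\end{lemma}

\begin{proof}
Translate $X\times X'$ into a dyadic cube $Q_0\subset\R^{2d}$ of side at
least $1$. For a unit dyadic cube $Q$, let $\omega(Q)$ be $1$ if $Q$ meets
$X\times X'$, and $0$ otherwise. For a larger dyadic cube, let $\omega(Q)$ be
the minimum of $\operatorname{side}(Q)^m$ and the sum of $\omega$ over its
children. Then $\omega(Q_0)$ is the cost of some cover by cubes, so
$\omega(Q_0)\ge c\,\CC(X,X')$.

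Give $Q_0$ mass $\omega(Q_0)$. Repeatedly divide the mass of each cube among
its children in proportion to $\omega$, and place the mass of each unit cube
on one of its points of $X\times X'$. Every cube $Q$ receives at most
$\omega(Q)\le\operatorname{side}(Q)^m$. A small constant multiple of this
measure is the required $\theta$.

The same construction gives measures on $X$ and $X'$, of masses at least
$c\,\CC(X)$ and $c\,\CC(X')$, under which balls of radius $t\ge1$ have mass at
most $t^s$. Integrating their product over any cover of $X\times X'$ proves
the last claim.
\end{proof}

A \emph{scale} is a number $r\in\{1,2,4,\dots\}$. Write
$\gamma_r=\gamma\cap B_r$.

\begin{definition}
The scale $r$ is \emph{thick for $\gamma$} if
$\CC(\gamma_r)>c_1^{-1/2}r^{s-\delta/2}$. It is \emph{thick for the pair}
$(\gamma,\gamma')$ if $\CC(\gamma_r,\gamma'_r)>r^{m-\delta}$.
\end{definition}

Finite chains have only finitely many thick scales. By
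Lemma~\ref{lem:frostman}, a scale that is thick for both $\gamma$ and
$\gamma'$ is thick for the pair.

\subsection{Random rotations}

In this subsection the chains are fixed, and $g,g'$ are independent uniform
elements of the orthogonal group. Let $\Pi:\R^d\to\R^m$ be the projection
onto the first $m$ coordinates. The image under $\Pi$ of the uniform law on a
sphere is the uniform law on an $m$-dimensional ball of the same radius.
Conditioning on one of the rotations, we obtain for $y\in\R^m$ and $t>0$ that
\begin{equation}\label{eq:rot}
\P\bigl(|\Pi(gx-g'x')-y|\le t\bigr)\le\Bigl(\frac t{\max(|x|,|x'|)}\Bigr)^m .
\end{equation}
Estimating the area of a spherical cap also gives
\begin{equation}\label{eq:cap}
\P(|\pi gx|\le t)\le C(t/|x|)^{d-1}.
\end{equation}

\begin{lemma}\label{lem:near}
Let $W_r$ be the set of $y\in\R^m$ such that $|\Pi(gx-g'x')-y|\le1$ for some
$x\in\gamma_r$ and $x'\in\gamma'_r$. Then
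\[
\vol(W_r)\le C\,\CC(\gamma_r,\gamma'_r)\qquad\text{and}\qquad
\E\vol(W_r)\ge\frac{c\,\CC(\gamma_r,\gamma'_r)}{\log 2r}.
\]
\end{lemma}

\begin{proof}
A product of two balls of radius $t\ge1$ contributes to $W_r$ a subset of a
ball of radius $3t$. This gives the first bound.

For the second, take $\theta$ on $\gamma_r\times\gamma'_r$ from
Lemma~\ref{lem:frostman}, and put
\[
\varphi(y)=\theta\{(x,x'):|\Pi(gx-g'x')-y|\le1\}.
\]
This function vanishes outside $W_r$, and $\int\varphi=c|\theta|$. By
\eqref{eq:rot},
\[
\E\int\varphi^2\le C\iint
\max\bigl(1,|x-\tilde x|,|x'-\tilde x'|\bigr)^{-m}
\,d\theta(x,x')\,d\theta(\tilde x,\tilde x')\le C|\theta|\log2r,
\]
because each dyadic range of the maximum contributes at most $C|\theta|$. Now
apply the Cauchy--Schwarz inequality
$(\E\int\varphi)^2\le\E\vol(W_r)\cdot\E\int\varphi^2$.
\end{proof}

Say that $y\in\R^m$ is \emph{$\rho$-shielded} if $|\Pi(gx-g'x')-y|\le2$ for
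some $x\in\gamma$ and $x'\in\gamma'$ with $\max(|x|,|x'|)>\rho$.

\begin{lemma}\label{lem:far}
Let $\rho\ge1$. If no scale larger than $\rho$ is thick for the pair, then
each $y$ is $\rho$-shielded with probability at most $C\rho^{-\delta}$.
\end{lemma}

\begin{proof}
Fix a scale $R>\rho$, and consider the pairs $(x,x')$ with
$R/2<\max(|x|,|x'|)\le R$. Cover them by products of balls with
$\sum r_k^m\le2R^{m-\delta}$, and choose one such pair from each product that
contains one. If some pair in the $k$th product shields $y$, then the chosen
pair satisfies $|\Pi(gx-g'x')-y|\le6r_k$. By \eqref{eq:rot}, the total
probability is at most $C\sum(r_k/R)^m\le CR^{-\delta}$. Sum over $R$.
\end{proof}

\begin{lemma}\label{lem:narrow}
Let $\rho\ge1$ and $\ell=\lceil5\rho^{\kappa+\delta}\rceil$. If no scale
larger than $\rho$ is thick for $\gamma$, then $g\gamma$ is
$(\rho,\ell)$-narrow with probability at least $1-C\rho^{-\delta}$.
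\end{lemma}

\begin{proof}
Put $R_0=\rho^\kappa$. The heights of the beads in $B_{R_0}$ occupy at most
$4R_0$ unit intervals. For each scale $R>R_0$, cover the beads with
$R/2<|x|\le R$ by balls, each containing such a bead, with
$\sum r_k^s\le CR^{s-\delta/2}$. By \eqref{eq:cap}, the rotated $k$th ball
meets the cylinder $\{|\pi x|\le\rho\}$ with probability at most
$C(\max(\rho,r_k)/R)^{d-1}$.

Consider first the balls with $r_k>\rho$. Since $d-1>2s$,
\[
\sum_k(r_k/R)^{d-1}\le\Bigl(\sum_k(r_k/R)^s\Bigr)^{(d-1)/s}\le CR^{-\delta}.
\]
So, except with probability $C\rho^{-\delta}$, none of these balls, at any
scale, meets the cylinder.

Each remaining ball occupies at most $4r_k\le4r_k^s$ intervals of heights.
The expected number of intervals occupied by those that meet the cylinder is
therefore at most
\[
C\sum_{R>R_0}R^s(\rho/R)^{d-1}\le C\rho^{d-1}R_0^{s-d+1}=CR_0,
\]
by the choice of $\kappa$. This number exceeds $R_0\rho^\delta$ with
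probability at most $C\rho^{-\delta}$.
\end{proof}

\subsection{Thick scales are rare}

From now until the end of this section, $\gamma$ and $\gamma'$ are independent
with law $\P_z$.

\begin{lemma}\label{lem:top}
Let $\mathcal E_r$ be the event that $r$ is thick for the pair, and that no
larger scale is thick for $\gamma$, for $\gamma'$, or for the pair. Then
$\P(\mathcal E_r)\le Cr^{-1/5}$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Put $\rho=r^{1+\delta}$ and
$\ell=\lceil5\rho^{\kappa+\delta}\rceil$. Fix
$(\gamma,\gamma')\in\mathcal E_r$, and rotate the chains by $g$ and $g'$. If
both rotated chains are $(\rho,\ell)$-narrow, let $W$ be the set of points of
$W_r$ that are not $\rho$-shielded. Otherwise let $W$ be empty. The set $W_r$
lies in the ball of radius $2r+1$ about the origin. Hence Lemmas
\ref{lem:near}, \ref{lem:far} and \ref{lem:narrow} give
\begin{equation}\label{eq:W}
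\E\vol(W)\ge\frac{cr^{m-\delta}}{\log2r}-Cr^m\rho^{-\delta}
\ge\frac{c'r^{m-\delta}}{\log r}.
\end{equation}

We claim that $\vol(W)\le C\,T(g\gamma,g'\gamma')$. Let $y\in W$, and for
$t\in\R$ consider the distance in $\R^{d-1}=\R^m\times\R$ between the sets
$\pi g\gamma$ and $\pi g'\gamma'+(y,t)$. It is continuous in $t$ and tends to
infinity as $t\to\infty$. Since $y\in W_r$, it is at most $1$ for some $t$.
Choose $t$ for which it equals $2$, and let beads $x_i,x'_j$ attain this
distance. Then $(i,j)$ is a contact of the rotated chains, with
$u=\pi g'x'_j+(y,t)-\pi gx_i$. Moreover,
\[
|\Pi(gx_i-g'x'_j)-y|\le2 .
\]
As $y$ is not shielded, both beads lie in $B_\rho$. Thus $W$ is covered by
balls of radius $2$, one for each contact counted by $T$. This proves the
claim.

The law of $(\gamma,\gamma')$ is invariant under separate rotations. So the
claim, \eqref{eq:W} and Lemma~\ref{lem:exchange} yield
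\[
\P(\mathcal E_r)\,\frac{r^{m-\delta}}{\log r}\le C(\rho\ell)^2
\le Cr^{(1+\delta)(2+2\kappa+2\delta)} .
\]
For $d\ge7$ we have
\begin{equation}\label{eq:seven}
2+2\kappa=\frac{6d}{d+2}\le m-\frac13 .
\end{equation}
Since also $2+2\kappa<6$, it follows that
$\P(\mathcal E_r)\le Cr^{-1/3+10\delta}\log r\le Cr^{-1/5}$.
\end{proof}

\begin{lemma}\label{lem:join}
Let $r$ be a scale, and let $b$ be uniform on $B_r$ and independent of
$\gamma,\gamma'$. Then $b$ is a cut bond of $\gamma\circ b\circ\gamma'$ with
probability at least $1-Cr^{-\delta}$.
\end{lemma}

\begin{proof}
Let $q_R$ be the probability that $R$ is the largest thick scale for $\gamma$.
If this holds for both chains, then $R$ is thick for the pair, and
$\mathcal E_{R'}$ occurs for some $R'\ge R$. Thus
\[
q_R^2\le\sum_{R'\ge R}\P(\mathcal E_{R'})\le CR^{-1/5}.
\]
If some scale $R\ge r$ is thick for the pair, then either some scale $R\ge r$
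is thick for one of the chains, or $\mathcal E_R$ occurs for some $R\ge r$.
This has probability at most $Cr^{-1/10}$.

Fix a pair with no thick scale $R\ge r$, and rotate it by $g,g'$. The vector
$\Pi b$ has density at most $Cr^{-m}$. By Lemmas \ref{lem:near} and
\ref{lem:far}, except with probability $Cr^{-\delta}$, it lies outside $W_r$
and is not $r$-shielded. Also $|h(b)|\ge1$, except with probability $C/r$.
Using rotation invariance again, we conclude that, with probability at least
$1-Cr^{-\delta}$,
\[
|h(b)|\ge1\qquad\text{and}\qquad\dist\bigl(\pi\gamma,\pi(\gamma'+b)\bigr)>1 .
\]
Finally, the beads of $\gamma$ have the same law when seen from its last bead
as when seen from its first.
\end{proof}

\begin{note}\rm
The restriction $d\ge7$ comes from \eqref{eq:seven}. One dimension is used up
by the vertical signs, and another by sliding the projections apart. Even with
the ideal bound $\E_nK\le C\rho^2$, we would be comparing $r^{d-2}$ with
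$r^4$. So dimensions five and six need a further idea.
\end{note}

\section{Counting chains}\label{sec:count}

\subsection{Bounding the partition function}

Let $u_r$ be the uniform density on $B_r$. By (A1), $f\ge\eta_ru_r$ for some
$\eta_r>0$.

\begin{lemma}\label{lem:A}
There is a constant $A$ such that $1\le a_n\le A$ for all $n$.
\end{lemma}

\begin{proof}
Fix $r$ so that the probability in Lemma~\ref{lem:join} is at least $1/2$.
Since $N$ is at most the length of the chain, \eqref{eq:glue} gives
\[
z\chi'(z)\ge\chi(z)\,\E_zN\ge\tfrac12z\eta_r\chi(z)^2 .
\]
Integrating this bound on $-(1/\chi)'$ from $z$ to $z_c$ yields
$\chi(z)\le C/(z_c-z)$.

We pass to coefficients as in \cite{Hu}. By submultiplicativity,
$2(Z_nz^n)^{1/2}\le Z_kz^k+Z_{n-k}z^{n-k}$. Summing over $0\le k\le n$ gives
$Z_nz^n\le\chi(z)^2/(n+1)^2$. Now take $z=z_c(1-1/(n+2))$.
\end{proof}

Together with \eqref{eq:rep}, this gives the following \emph{domination}
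property. For any fixed division of the bonds into blocks of lengths
$l_1,\dots,l_k$,
\begin{equation}\label{eq:dom}
\P_n\le A^k\,\P_{l_1}\otimes\dots\otimes\P_{l_k}.
\end{equation}
In particular, each bond has density at most $Cf$ under $\P_n$.

\begin{lemma}\label{lem:amplify}
For each $\eps>0$ there is $\tau>0$ with the following property. Suppose that
$\P_l(\mathcal B)\le\tau$, and put $k=\lfloor n/l\rfloor$. Then, with
$\P_n$-probability at least $1-A2^{-k}$, at most $\eps k$ of the first $k$
successive blocks of length $l$ belong to $\mathcal B$.
\end{lemma}

\begin{proof}
By \eqref{eq:dom}, the probability of failure is at most
$A^{k+1}2^k\tau^{\eps k}$. Take $\tau^\eps=1/(4A)$.
\end{proof}

\subsection{The chain spreads out}

\begin{lemma}\label{lem:many}
For each $\tau>0$ there is $c_\tau>0$ such that, for every sufficiently large
integer $w$, some $l\in[w,2w]$ satisfies $\P_l(N<c_\tau w)\le\tau$.
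\end{lemma}

\begin{proof}
Take $z=z_c(1-1/w)$, so that $w\le\chi(z)\le Aw$, and put $p=\P_z(N\le k)$.
If $\gamma$ and $\gamma'$ each have at most $k$ cut bonds, then
$\gamma\circ b\circ\gamma'$ has at most $2k+1$. By \eqref{eq:glue} and
Lemma~\ref{lem:join},
\[
z\eta_r\chi(z)^2\bigl(p^2-Cr^{-\delta}\bigr)\le(2k+1)\chi(z).
\]
Choose $r$ large, then $c_\tau$ small, and take $k=\lfloor c_\tau w\rfloor$.
For large $w$ this gives $p\le\tau/(16A)$. Each length in $[w,2w]$ has
$\P_z$-probability at least $1/(16Aw)$, so one of them has the required
property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Put $\tau=2^{-d-1}/A$. By Lemma~\ref{lem:many}, Note~\ref{note:signs} and the
Littlewood--Offord inequality, there are $c_2,w_0>0$ such that, for every
integer $w\ge w_0$, some $l\in[w,2w]$ satisfies
$\P_l(|x_l|\le c_2\sqrt w)\le\tau$.

We may assume that $n$ is large. Put $w_j=\lfloor n4^{-j}\rfloor$, and let $J$
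be the last index with $w_J\ge w_0$. Choose lengths $l_j\in[w_j,2w_j]$ as
above for $1\le j\le J$. Their sum is less than $n$, so the chain begins with
successive blocks of these lengths. Call the $j$th block \emph{long} if its
endpoints are more than $c_2\sqrt{w_j}$ apart. By \eqref{eq:dom}, the
probability that fewer than three blocks are long is at most
\[
A^{J+1}J^2\tau^{J-2}\le C2^{-dJ}\le Cn^{-d/2}.
\]

Suppose instead that the $j$th block is the third long one. Apply
\eqref{eq:dom} to the first $j$ blocks and the rest of the chain. Under the
product measure this event has probability at most $j^2\tau^{j-3}$. Given the
norms of the displacements of the blocks, their directions are independent and
uniform. The sum of the three long displacements then has Fourier transform at
most $C(1+\sqrt{w_j}\,|\xi|)^{-3(d-1)/2}$, and hence density at most
$Cw_j^{-d/2}$. Therefore
\[
\P_n(|x_n-y|\le R)\le Cn^{-d/2}
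+C\sum_{j\ge3}A^{j+1}j^2\tau^{j-3}R^d\Bigl(\frac{4^j}n\Bigr)^{d/2}
\le C\Bigl(\frac R{\sqrt n}\Bigr)^d.\qedhere
\]
\end{proof}

By \eqref{eq:dom}, the same bound holds for $x_q-x_p$, with $q-p$ in place
of~$n$.

\subsection{Marked bonds}\label{sec:marks}

Fix $r\ge1$. For $\mathbf l=(l_0,\dots,l_k)$, let $\Q_{\mathbf l}$ be the law
of the chain obtained from independent \emph{pieces}, with laws
$\P_{l_0},\dots,\P_{l_k}$, by joining them with $k$ independent bonds uniform
on $B_r$. Let $H_\times$ be the energy of the pairs of beads in different
pieces. Such a pair $x_p,x_q$ is within distance $1$ with probability at most
$r^{-d}$, because of a joining bond. By Theorem~\ref{thm:main}(b), this
probability is also at most $C_k(q-p)^{-d/2}$. There are at most $ku$ such
pairs with $q-p=u$, so
\begin{equation}\label{eq:cross}
\Q_{\mathbf l}(H_\times>0)\le C_k\sum_{u\ge1}u\min(r^{-d},u^{-d/2})
\le C_kr^{4-d}.
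\end{equation}

Let $\phi=u_r/f$, which is bounded, and let $S=\sum_i\phi(b_i)$. Directly from
the definitions, for $F\ge0$,
\begin{equation}\label{eq:mark}
a_n\,\E_n\Bigl[F\sum_{i_1<\dots<i_k}\phi(b_{i_1})\cdots\phi(b_{i_k})\Bigr]
=z_c^k\sum_{l_0+\dots+l_k=n-k}a_{l_0}\cdots a_{l_k}\,
\Q_{\mathbf l}\bigl[Fe^{-H_\times}\bigr].
\end{equation}
In this subsection put $G(s)=\sum a_ns^n$, where $s$ now denotes a variable in
$(0,1)$, and let
\[
\beta=\liminf_{s\uparrow1}(1-s)G(s)\in[1,A].
\]
The next lemma includes Theorem~\ref{thm:main}(a).

\begin{lemma}\label{lem:S}
We have $a_n\to\beta$. For each $\eps>0$ and all sufficiently large $r$, the
probability $\P_n(|S/(z_c\beta n)-1|>\eps)$ decays exponentially in $n$.
\end{lemma}

\begin{proof}
We start with the upper tail of $S$, for arbitrary $r$. Put $t=1/(z_cG(s))$.
Expanding the product and using \eqref{eq:mark} gives
\[
\sum_na_ns^n\,\E_n\prod_{i=1}^n\bigl(1+t\phi(b_i)\bigr)
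\le G(s)\sum_k\bigl(tsz_cG(s)\bigr)^k<\infty .
\]
Since $\log(1+x)\ge x(1-x)$, Markov's inequality yields
\[
\P_n(S\ge\lambda n)\le
C_s\exp\bigl(n\bigl[\log(1/s)-t\lambda(1-t\|\phi\|_\infty)\bigr]\bigr).
\]
Along a sequence $s\uparrow1$ realizing $\beta$, we have $t\to0$ and
$t^{-1}\log(1/s)\to z_c\beta$. So this probability decays exponentially for
every $\lambda>z_c\beta$. As $S/n$ is bounded, $\E_nS\le(z_c\beta+o(1))n$.

Write $\Sigma_n=\sum_{l<n}a_la_{n-1-l}$. By \eqref{eq:mark} with $k=1$, and by
\eqref{eq:cross},
\begin{equation}\label{eq:ES}
z_c(1-Cr^{4-d})\Sigma_n\le a_n\E_nS\le z_c\Sigma_n .
\end{equation}
Since $r$ is arbitrary, it follows that
\begin{equation}\label{eq:conv}
\Sigma_n\le(\beta+o(1))\,na_n .
\end{equation}
Hence $G(s)^2\le(\beta+o(1))G'(s)$ as $s\uparrow1$. Integration gives
$\limsup(1-s)G(s)\le\beta$. By the Tauberian theorem, the Ces\`aro means of
$(a_n)$ converge to $\beta$.

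Let $\alpha=\liminf a_n\in[1,\beta]$. Expanding
$\sum_{l<n}(a_l-\alpha)(a_{n-1-l}-\alpha)\ge-o(n)$ gives
$\Sigma_n/n\ge2\alpha\beta-\alpha^2-o(1)$. Comparing with \eqref{eq:conv}
along a subsequence realizing $\alpha$, we obtain
$2\alpha\beta-\alpha^2\le\alpha\beta$, so $\alpha=\beta$. Consequently
$n^{-1}\sum_{l<n}|a_l-\beta|\to0$, and $\Sigma_n/n\to\beta^2$.

Take a sequence $l\to\infty$ with $a_l\to\beta$. Along it, \eqref{eq:ES} shows
that $S/(z_c\beta l)$ has $\P_l$-mean at least $1-Cr^{4-d}-o(1)$. By the upper
tail bound, the positive part of $S/(z_c\beta l)-1$ has mean $o(1)$. Thus
\[
\P_l\bigl(S<(1-\eps)z_c\beta l\bigr)\le Cr^{4-d}/\eps+o(1).
\]
Take $r$ large, and then $l$ large, so that this is below the $\tau$ of
Lemma~\ref{lem:amplify}. Since $S$ is nonnegative and additive over blocks,
that lemma shows that $S\ge(1-\eps)^2z_c\beta(n-l)$ outside an event of
exponentially small $\P_n$-probability. This proves the lower tail bound. It
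also gives $\limsup a_n\le\beta/(1-\eps)^2$, by \eqref{eq:ES}. Let $\eps\to0$.
\end{proof}

Let $\Q_{n,k}$ be the mixture of the $\Q_{\mathbf l}$ in which $\mathbf l$ is
uniform among the nonnegative integer solutions of $l_0+\dots+l_k=n-k$.

\begin{lemma}\label{lem:TV}
For each $k\ge1$ and $\eps>0$, there is $r$ such that the total variation
distance between $\P_n$ and $\Q_{n,k}$ is at most $\eps$ for all large $n$.
\end{lemma}

\begin{proof}
Let $0\le F\le1$, and divide \eqref{eq:mark} by $\beta(z_c\beta n)^k/k!$. The
sum on the left of \eqref{eq:mark} equals $S^k/k!+O(n^{k-1})$. So, by
Lemma~\ref{lem:S}, for large $r$ the left side differs from $\E_nF$ by at most
$\eps/3+o(1)$. The sum on the right has $(1+o(1))n^k/k!$ terms, and
$a_l\to\beta$. By \eqref{eq:cross}, the right side differs from $\Q_{n,k}[F]$
by at most $C_kr^{4-d}+o(1)$. All errors are uniform in $F$.
\end{proof}

\section{The scaling limit}\label{sec:limit}

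\subsection{Bounding correlations}

\begin{lemma}\label{lem:cov}
For $1\le i<j\le n$, we have $|\E_n[b_i\cdot b_j]|\le C(j-i)^{-5/4}$.
\end{lemma}

\begin{proof}
By rotation invariance, it suffices to bound $\E_nF$ for $F=h(b_i)h(b_j)$. We
may assume that $M=j-i$ is large. Put $J=\lceil2\log M\rceil$,
$w=\lfloor M/(3J)\rfloor$ and $\tau=1/(eA)$. Take $l\in[w,2w]$ from
Lemma~\ref{lem:many}, and fix $J$ successive blocks of length $l$ strictly
between $b_i$ and $b_j$.

Call a block \emph{usable} if, as a chain in its own right, it has a cut bond
with at least $c_\tau w/3$ bonds of the block on each side. This holds
whenever the block has at least $c_\tau w$ cut bonds. Apply \eqref{eq:dom},
taking $b_i$ and $b_j$ as separate blocks. The event that no block is usable
contributes at most $C(A\tau)^J\le CM^{-2}$ to $\E_n|F|$.

On the complementary event $\mathcal U$, let $b_k$ be the first such bond in
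the first usable block. Let $H^\circ$ be the energy with all pairs $p<k\le q$
omitted. Changing the signs of all $h(b_p)$, $p\ge k$, is an involution of
$\mathcal U$. It preserves $k$, $H^\circ$ and the measure
$\prod f(b_p)\,db_p$, and it changes the sign of $F$. So $Fe^{-H^\circ}$
integrates to zero over $\mathcal U$.

We have $H^\circ\le H$, with equality unless $|x_q-x_p|\le1$ for some
$p<k\le q$. Such a pair cannot lie within the chosen block. It therefore
satisfies
\begin{equation}\label{eq:pq}
q-p\ge c_\tau w/3,\qquad p<j,\qquad q>i .
\end{equation}
It follows that $|\E_n[F;\mathcal U]|$ is at most the sum, over the $J$ blocks
and the pairs in \eqref{eq:pq}, of
\[
\frac1{Z_n}\int|F|\,e^{-H^\circ}\,
\one\{b_k\text{ is in the block}\}\,\one\{|x_q-x_p|\le1\}
\prod_vf(b_v)\,db_v .
\]
In each term, $H^\circ$ is at least the sum of the energies of the block, the
part before it, and the part after it. Hence \eqref{eq:dom} applies to this
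weight too. Subdivide further at $x_p$, at $x_q$, and at both ends of $b_i$
and of $b_j$. One of the resulting blocks lies between $x_p$ and $x_q$,
contains neither $b_i$ nor $b_j$, and has length at least $(q-p-2)/5$.
Applying Theorem~\ref{thm:main}(b) to it bounds the term by $C(q-p)^{-d/2}$.

At most $M+u$ pairs in \eqref{eq:pq} have $q-p=u$. The total is thus at most
\[
CJMw^{1-d/2}\le CM^{2-d/2}(\log M)^{d/2}\le CM^{-5/4}.\qedhere
\]
\end{proof}

In particular, $\E_n|x_n|^2\le Cn$.

\begin{lemma}\label{lem:four}
We have $\E_n|x_n|^4\le Cn^2$.
\end{lemma}

\begin{proof}
Put $M_n=\max_{1\le l\le n}l^{-2}\E_l|x_l|^4$. By Lemma~\ref{lem:S}, we can
fix $r$ so that $S\ge0.9z_c\beta n$ outside an event of exponentially small
probability. Since $\E_n|x_n|^8\le Cn^8$, the exceptional event contributes
$o(1)$ to $\E_n|x_n|^4$.

Let $l+l'=n-1$. Under $\Q_{(l,l')}$, the vector $x_n$ is a sum of three
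independent symmetric vectors. By the bound on second moments,
\[
\Q_{(l,l')}\bigl[|x_n|^4\bigr]\le(l^2+l'^2)M_{n-1}+Cn^2 .
\]
Using \eqref{eq:mark} with $k=1$, together with $a_l\to\beta$, we get
\[
n^{-2}\E_n|x_n|^4\le\frac{\E_n[|x_n|^4S]}{0.9z_c\beta n^3}+o(1)
\le\frac1{0.9}\Bigl(\frac23+o(1)\Bigr)M_{n-1}+C .
\]
Since $2/3<0.9$, the sequence $M_n$ is bounded.
\end{proof}

\subsection{Local averages converge}

\begin{lemma}\label{lem:local}
Let $\psi:(\R^d)^w\to[-1,1]$ be measurable, and put
\[
X_n=\frac1n\sum_{i=0}^{n-w}\psi(b_{i+1},\dots,b_{i+w}).
\]
Then $e_n:=\E_nX_n$ converges as $n\to\infty$.
\end{lemma}

\begin{proof}
When two pieces are joined, $nX_n$ is additive up to an error $O(w)$. So
Lemma~\ref{lem:TV}, with $k=1$, gives $e_n=\bar e_n+o(1)$, where
$\bar e_n=2n^{-2}\sum_{l<n}le_l$. Consequently
\[
\bar e_{n+1}-\bar e_n=\frac{2ne_n-(2n+1)\bar e_n}{(n+1)^2}=o(1/n).
\]
Thus, for every $\eps>0$, we have $e_l-e_n\to0$ uniformly in
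$\eps n\le l\le n$.

Let $v_n$ be the variance of $X_n$ under $\P_n$. Apply Lemma~\ref{lem:TV} to
$(X_n-e_n)^2$. By the independence of the two pieces and the previous
paragraph,
\[
v_n=\frac2{n^3}\sum_{l<n}l^2v_l+o(1).
\]
Hence $\limsup v_n\le\frac23\limsup v_n$, and so $v_n\to0$.

Given $\eps>0$, choose $l\ge w/\eps$ so large that $\P_l(|X_l-e_l|>\eps)$ is
below the $\tau$ of Lemma~\ref{lem:amplify}. That lemma gives
$\limsup_n|e_n-e_l|\le C\eps$, with an absolute constant $C$. Thus $(e_n)$ is
a Cauchy sequence.
\end{proof}

\subsection{Convergence to Brownian motion}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c) and (d)]
Write $n^{-1}\E_n|x_n|^2=n^{-1}\sum_{i,j}\E_n[b_i\cdot b_j]$. By
Lemma~\ref{lem:cov}, the terms with $|i-j|>w$ contribute $O(w^{-1/4})$,
uniformly in $n$. The bonds have uniformly bounded fourth moments, so the
remaining terms can be truncated at a large level with a uniformly small
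error. Lemma~\ref{lem:local} applies to the truncated sum. Hence
$n^{-1}\E_n|x_n|^2$ has a finite limit $D$, and $D>0$ by part (b). This
proves~(c).

By \eqref{eq:dom} and Lemma~\ref{lem:four}, $\E_n|x_q-x_p|^4\le C(q-p)^2$. So
Kolmogorov's criterion gives tightness. It remains to identify the
finite-dimensional distributions. Fix times $0=t_0<\dots<t_p=1$ and vectors
$\xi_1,\dots,\xi_p\in\R^d$, and put
\[
\Xi=\frac1{\sqrt n}\sum_{j=1}^p
\xi_j\cdot\bigl(x_{\lfloor nt_j\rfloor}-x_{\lfloor nt_{j-1}\rfloor}\bigr),
\qquad
\sigma^2=\frac Dd\sum_{j=1}^p|\xi_j|^2(t_j-t_{j-1}).
\]

Fix $k$ and $r$, consider $\Xi$ under $\Q_{\mathbf l}$, and let
$\Delta=\max_il_i/n$. Discard the joining bonds, and the at most $p$ pieces
that contain one of the times $\lfloor nt_j\rfloor$ in their interior. This
changes $\Xi$ by at most $C\sqrt\Delta+o(1)$ in $L^2$. What remains is a sum
of independent centred variables, one for each remaining piece. By (c) and
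rotation invariance, their variances add up to $\sigma^2+O(\Delta)+o(1)$. By
Lemma~\ref{lem:four}, their third absolute moments add up to at most
$C\sum_i(l_i/n)^{3/2}\le C\sqrt\Delta$. Taylor expansion of the characteristic
functions gives
\[
\bigl|\Q_{\mathbf l}[e^{\mathrm i\Xi}]-e^{-\sigma^2/2}\bigr|
\le C\sqrt\Delta+o(1).
\]
Here $C$ does not depend on $k$ or $r$, and the term $o(1)$ is uniform in
$\mathbf l$.

Under $\Q_{n,k}$, as $n\to\infty$, the variable $\Delta$ converges in law to
the largest spacing $\Delta_k$ of $k$ independent uniform points in $[0,1]$.
By Lemma~\ref{lem:TV},
\[
\limsup_{n\to\infty}\bigl|\E_ne^{\mathrm i\Xi}-e^{-\sigma^2/2}\bigr|
\le C\,\E\sqrt{\Delta_k}.
\]
The right side tends to zero as $k\to\infty$, which proves (d).
\end{proof}

\begin{thebibliography}{DMPS26}

\bibitem[ABR16]{ABR}
L.~Avena, E.~Bolthausen and C.~Ritzmann.
A local CLT for convolution equations with an application to weakly
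self-avoiding random walks. \emph{Ann. Probab.} 44 (2016), 206--234.

\bibitem[BS85]{BS}
D.~Brydges and T.~Spencer.
Self-avoiding walk in 5 or more dimensions.
\emph{Comm. Math. Phys.} 97 (1985), 125--148.

\bibitem[DMPS26]{DMPS}
H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade.
A random walk approach to high-dimensional critical phenomena.
arXiv:2605.21438, 2026.

\bibitem[Erd45]{Er}
P.~Erd\H os. On a lemma of Littlewood and Offord.
\emph{Bull. Amer. Math. Soc.} 51 (1945), 898--902.

\bibitem[HS92]{HS}
T.~Hara and G.~Slade.
Self-avoiding walk in five or more dimensions. I. The critical behaviour.
\emph{Comm. Math. Phys.} 147 (1992), 101--136.

\bibitem[Hut19]{Hu}
T.~Hutchcroft. Self-avoiding walk on nonunimodular transitive graphs.
\emph{Ann. Probab.} 47 (2019), 2801--2829.

\bibitem[Kes63]{Ke}
H.~Kesten. On the number of self-avoiding walks.
\emph{J. Math. Phys.} 4 (1963), 960--969.

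\bibitem[Mad95]{Ma}
N.~Madras. A rigorous bound on the critical exponent for the number of lattice
trees, animals, and polygons. \emph{J. Stat. Phys.} 78 (1995), 681--699.

\bibitem[Mat95]{Mat}
P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}.
Cambridge University Press, 1995.

\bibitem[MS93]{MS}
N.~Madras and G.~Slade. \emph{The Self-Avoiding Walk}. Birkh\"auser, 1993.

\bibitem[Ope26]{OAI}
OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs.
Preprint, github.com/openai/math, 2026.

\bibitem[Sla87]{Sl}
G.~Slade. The diffusion of self-avoiding random walk in high dimensions.
\emph{Comm. Math. Phys.} 110 (1987), 661--683.

\end{thebibliography}

\end{document}
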